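\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Hy}{\mathbf H}
\newcommand{\hi}{\mathbf H^\infty}
\newcommand{\one}{\mathbf 1}
\newcommand{\iso}{\operatorname{Isom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}

\title{Infinite-dimensional deformations of\\ real and complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
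\maketitle
\tableofcontents

\begin{abstract}
We prove that every lattice in $PU(1,n)$ has an infinite-dimensional analytic family of pairwise non-conjugate irreducible representations on the infinite-dimensional complex hyperbolic space, passing through any given one of Monod's exotic representations. The lengths of finitely many closed geodesics can be varied independently, and this also holds for real hyperbolic lattices acting on the infinite-dimensional real hyperbolic space. All these families come from one equivariant construction, which attaches a holomorphic bi-Lipschitz embedding $\Hy^n_\C\to\hi_\C$ to each small bounded function on $\Hy^n_\C$.
\end{abstract}

\section*{Introduction}
\subsection{Context}

The groups $PO(1,n)$ and $PU(1,n)$ act irreducibly on infinite-dimensional hyperbolic spaces. Over $\R$, these exotic representations were studied by Delzant \& Py \cite{DP} and classified by Monod \& Py \cite{MP}. Over $\C$, Monod \cite{Mo} constructed for every $0<t<1$ a representation
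\[\rho_t\colon PU(1,n)\longrightarrow PU(1,\infty)\]
that multiplies translation lengths and Cartan arguments by $t$. For $n=1$, Ruiz Stolowicz found a second parameter by means of horospherical combinations \cite{RS1}, and later completed the classification \cite{RS2}. For $n\geq2$, Wang \& Yang \cite{WY} showed that the $\rho_t$ and their complex conjugates are the only continuous irreducible representations on $\hi_\C$. So the representations of the Lie groups are now known, and they depend on at most two parameters.

For a lattice $\Gamma$, the corresponding problem is one of rigidity: do the exotic representations of the ambient group account for the representations of $\Gamma$, at least locally? Finite-dimensional experience suggests that they might. By the theorems of Goldman \& Millson \cite{GM} and Corlette \cite{Co}, a deformation inside $PU(1,N)$ of a cocompact lattice of $PU(1,n)$, $n\geq2$, preserves a copy of $\Hy^n_\C$ and changes no translation length. Real hyperbolic lattices can be bent \cite{JM}, but this uses a totally geodesic hypersurface.

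In infinite dimension, the closest earlier work is that of Xu \cite{Xu}, who proved that convex cocompactness in $\hi_\R$ is an open condition and deformed exotic representations of surface groups by bending. Duchesne \& Simon \cite{DS} have organized the actions of a group on all real hyperbolic spaces into a character variety, and they raise the question of its size for particular groups. For cocompact lattices of $PU(1,n)$, $n\geq 2$, bending is not available. To our knowledge no deformation of $\rho_t|_\Gamma$ was known, other than changing $t$.

The main result of this paper is that rigidity fails for \emph{every} lattice in $PO(1,n)$ and in $PU(1,n)$, by infinitely many parameters. No other simple Lie group can be added to this list: the lattices of the remaining non-compact simple groups have property (T), so they fix a point in $\hi_\R$ and in $\hi_\C$ (see \cite{FH}).

\subsection{Statements}

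Fix $n\geq1$ and $0<t<1$. A representation is \emph{irreducible} if it is non-elementary and preserves no proper hyperbolic subspace. It is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings of the group. A family of representations is \emph{analytic} if the image of each group element has a linear lift which depends real-analytically on the parameter, for the operator norm. Translation lengths are denoted by $\ell$.

\begin{teo}\label{A}
There is $\varepsilon>0$ with the following property. For every lattice $\Gamma<PU(1,n)$, the real functions $\varphi\in L^\infty(\Gamma\backslash\Hy^n_\C)$ with mean zero and $\|\varphi\|_\infty<\varepsilon$ parametrize an analytic family of representations
\[\rho_{t,\varphi}\colon\Gamma\longrightarrow PU(1,\infty),\qquad \rho_{t,0}=\rho_t|_\Gamma.\]
They are faithful, irreducible and pairwise non-conjugate in $\iso(\hi_\C)$. Each admits an equivariant holomorphic bi-Lipschitz embedding $\Hy^n_\C\to\hi_\C$. In particular they are convex cocompact if $\Gamma$ is cocompact.
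\end{teo}

These deformations are visible in the marked length spectrum, whose entries satisfy no local relation beyond the obvious ones.

\begin{teo}\label{B}
Let $\F=\R$ or $\C$, and let $\Gamma$ be a discrete subgroup of $PO(1,n)$ or of $PU(1,n)$, respectively. Let $\gamma_1,\dots,\gamma_k\in\Gamma$ be hyperbolic elements whose axes lie in distinct $\Gamma$-orbits. There is an analytic family of representations $\rho\colon\Gamma\to\iso(\hi_\F)$, parametrized by the points $(l_1,\dots,l_k)$ of a neighborhood of $(t\ell(\gamma_1),\dots,t\ell(\gamma_k))$ in $\R^k$, such that
\[\ell(\rho(\gamma_j))=l_j\qquad(1\leq j\leq k).\]
Each of them admits an equivariant bi-Lipschitz embedding $\Hy^n_\F\to\hi_\F$.
\end{teo}

A continuous representation of the ambient Lie group multiplies all translation lengths by the same factor. So, for $k\geq2$, almost none of these representations extend to it. Over $\R$, Theorem \ref{B} also shows that the character variety of \cite{DS} contains cells of every finite dimension, for every lattice of $PO(1,n)$, $n\geq2$.

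Both theorems are deduced from a construction in which no lattice appears. It plays the role that the Beltrami equation plays in Teichm\"uller theory \cite{AB}: the input is a small bounded function, and its symmetries become the deformed group.

\begin{teo}\label{C}
There is $\varepsilon>0$ such that to every real $\varphi\in L^\infty(\Hy^n_\C)$ with $\|\varphi\|_\infty<\varepsilon$ one can attach
\begin{enumerate}
\item a holomorphic bi-Lipschitz embedding $f_\varphi\colon\Hy^n_\C\to\hi_\C$ with total image;
\item a representation $\rho_{t,\varphi}$ into $PU(1,\infty)$ of the stabilizer of $\varphi$ in $PU(1,n)$, for which $f_\varphi$ is equivariant.
\end{enumerate}
One has $\rho_{t,0}=\rho_t$. For every subgroup $\Gamma<PU(1,n)$, the representations $\rho_{t,\varphi}|_\Gamma$, with $\varphi$ invariant under $\Gamma$, form an analytic family.
\end{teo}

These results are local. We do not claim that every representation near $\rho_t|_\Gamma$ is obtained in this way.

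As in \cite{Mo,RS1}, representations are built from kernels. The kernel of $\rho_t$ is $(1-\langle x,y\rangle)^t$, and invariant perturbations of it are easy to write down. The difficulty is to keep the signature $(1,\infty)$. We do this by looking for the new kernel as a Gram kernel $A_z*A_z^*$. Here $A_z$ is an operator, not required to be bounded, which is triangular with respect to the distance from a base point $z$. The equation to solve is that $A_z*A_z^*$ does not depend on $z$. Its linearization is a cohomological equation, and the main step (Proposition \ref{key}) solves it by an explicit formula with no loss in the estimates.

Several tools are classical. Atomic decompositions go back to Coifman \& Rochberg \cite{CR}, and algebras defined by off-diagonal decay to Frazier \& Jawerth \cite{FJ}. The triangular splitting is modelled on Bony's paraproduct \cite{Bo}. The relation between the Laplacian and powers of the kernel is Berezin's \cite{Be}. The final power series argument follows the method of Kodaira, Nirenberg \& Spencer \cite{KNS}.

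\section{Preliminaries}

Subsections 1.1 and 1.2 fix the notation and recall the representation $\rho_t$. Subsection 1.3 compares measurements made from different base points. Subsection 1.4 introduces the spaces of kernels in which the construction takes place.

\subsection{The complex hyperbolic space}

Let $X=\Hy^n_\C$ be the unit ball of $\C^n$, let $o$ be its center and let $G=PU(1,n)$. Put
\[\beta(x,y)=1-\langle x,y\rangle,\qquad\delta(x)=\beta(x,x),\qquad\cosh d(x,y)=\frac{|\beta(x,y)|}{\sqrt{\delta(x)\delta(y)}}.\]
Integrals over $X$ are taken for the invariant measure $\delta^{-n-1}d\mathrm{Leb}$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $n$ and $t$. Balls of radius $\sigma$ have volume $\lesssim e^{2n\sigma}$.

Let $(x|y)_z=\frac12\big(d(z,x)+d(z,y)-d(x,y)\big)$. The definitions give
\begin{equation}\label{basic}
\delta(x)\asymp e^{-2d(o,x)},\qquad|\beta(x,y)|\asymp e^{-2(x|y)_o},\qquad\frac{\delta(x)}{|\beta(x,y)|}\asymp e^{-2(o|y)_x},
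\end{equation}
as well as $|x-y|^2\leq2|\beta(x,y)|$. The \emph{shape} of a triple $(z;p,q)$ is
\[(r,a,b)=\big((p|q)_z,\ (z|q)_p,\ (z|p)_q\big).\]
Thus $d(p,q)=a+b$, $d(z,p)=r+a$ and $d(z,q)=r+b$. The space $X$ is CAT$(-1)$. Hence, up to an error $O(1)$, distances between points on the sides of this triangle can be read off the tripod with legs $r,a,b$. In particular:
\begin{itemize}
\item[(H1)] The point of $[p,q]$ at distance $(v|q)_p$ from $p$ is within $(p|q)_v+O(1)$ of $v$. So the points $v$ with $(v|q)_p\in[l,l+1]$ and $(p|q)_v\leq\sigma$ form a set of volume $\lesssim e^{2n\sigma}$.
\item[(H2)] $(x|y)_p\geq\min\{(x|w)_p,(w|y)_p\}-O(1)$.
\end{itemize}

The following numbers are fixed throughout. Their exact values are unimportant.
\[M=4n+8,\qquad L=M+20,\qquad m=L+2n+2,\qquad\mu=m-\tfrac t2,\qquad s=10m.\]
A \emph{weight} is a positive function on $X$ or on $X\times X$ whose logarithm is $L$-Lipschitz in each variable. Note that $2\mu-1>L+2n$.

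\subsection{The exotic representations}

A \emph{kernel} is a function $W$ on $X\times X$ which is holomorphic in the first variable and antiholomorphic in the second. It is determined by its restriction to the diagonal. Put $W^*(x,y)=\overline{W(y,x)}$, and call $W$ \emph{Hermitian} if $W=W^*$.

Write $\beta(x,y)^t=\sum_k\alpha_k\langle x,y\rangle^k$. Then $\alpha_0=1$, while $\alpha_k<0$ and $|\alpha_k|\asymp k^{-1-t}$ for $k\geq1$. Let $\langle\cdot,\cdot\rangle_k$ be the scalar product on homogeneous polynomials of degree $k$ whose reproducing kernel is $\langle x,y\rangle^k$. Let $V$ be the Hilbert space of holomorphic functions $f=\sum f_k$ on $X$ with
\[\|f\|^2=\sum_k|\alpha_k|^{-1}\langle f_k,f_k\rangle_k<\infty,\qquad\text{and put}\qquad B(f,f')=\sum_k\alpha_k^{-1}\langle f_k,f'_k\rangle_k.\]
The form $B$ is strongly non-degenerate of signature $(1,\infty)$, and $B(f,\beta(\cdot,x)^t)=f(x)$. We take $\hi_\C$ to be the space of positive lines in $V$. It is given the complex structure of the conjugate space, so that antiholomorphic maps to $V$ induce holomorphic maps to $\hi_\C$.

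For $g\in G$ with $go=z$, let $J_g(x)=\beta(x,z)/\sqrt{\delta(z)}$. By \cite[Theorem 2.2.2]{Ru},
\begin{equation}\label{auto}
\beta(g^{-1}x,g^{-1}y)=\beta(x,y)\big/J_g(x)\overline{J_g(y)}.
\end{equation}
Using principal branches, define
\[\pi(g)f(x)=J_g(x)^tf(g^{-1}x),\qquad gW(x,y)=J_g(x)^t\,\overline{J_g(y)^t}\,W(g^{-1}x,g^{-1}y).\]
The second formula is an action of $G$ on kernels. It fixes $\beta^t$, so $W/\beta^t$ transforms as a function on $X\times X$. The first formula is a projective representation preserving $B$. It makes the map $f_0(x)=[\beta(\cdot,x)^t]$ equivariant, and $\cosh d(f_0x,f_0y)=(\cosh d(x,y))^t$. The induced representation $G\to PU(1,\infty)$ is the representation $\rho_t$ of \cite{Mo}.

Complex conjugation acts by $\iota f(x)=\overline{f(\bar x)}$ and $\iota W(x,y)=\overline{W(\bar x,\bar y)}$. A construction is called \emph{natural} if it commutes with $G$ and with $\iota$, acting on all the data, base points included.

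\subsection{Atoms and change of base point}

We use the Bergman reproducing formula \cite[Theorem 2.2]{Zh}. For $N>n$ there is $c_N>0$ such that
\begin{equation}\label{berg}
f(x)=c_N\int f(p)\,\delta(p)^N\beta(x,p)^{-N}\,dp
\end{equation}
for every holomorphic $f$ with $\int|f|\delta^N<\infty$.

Let $R=\sum x_i\partial_{x_i}$, so that $(1+R/\nu)\beta(\cdot,p)^{-\nu}=\beta(\cdot,p)^{-\nu-1}$. The operators
\[D=\prod_{j=0}^{m-1}\Big(1+\frac R{m-t+j}\Big),\qquad D'=\prod_{j=0}^{m-1}\Big(1+\frac R{j-t}\Big)\]
satisfy $D\beta(\cdot,p)^{t-m}=\beta(\cdot,p)^{-2\mu}$ and $D'\beta(\cdot,p)^t=\beta(\cdot,p)^{t-m}$. In degree $k$, each acts by a real scalar of modulus $\asymp(1+k)^m$. Define
\[\psi_p=\delta(p)^\mu\beta(\cdot,p)^{t-m},\qquad\lambda_p(f)=c_{2\mu}\,\delta(p)^\mu Df(p),\qquad|f|_p=\delta(p)^\mu\max_{j\leq m}\|\nabla^jf(p)\|,\]
where $\nabla^j$ is the Euclidean derivative of order $j$. If $\int|\lambda_p(f)|\delta(p)^\mu dp<\infty$, for instance if $|f|_p$ is bounded by a weight, then
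\begin{equation}\label{repr}
f=\int\lambda_p(f)\,\psi_p\,dp.
\end{equation}
Indeed, applying the injective operator $D$ turns \eqref{repr} into \eqref{berg}. For kernels, put
\[|W|^o(p,q)=\delta(p)^\mu\delta(q)^\mu\max_{j,k\leq m}\|\nabla_x^j\overline\nabla{}_y^kW(p,q)\|.\]

These objects are based at $o$. For $z=go$ we transport them:
\[\psi^z_{gp}=\pi(g)\psi_p,\qquad\lambda^z_{gp}=\lambda_p\circ\pi(g)^{-1},\qquad|\pi(g)f|^z_{gp}=|f|_p,\qquad|gW|^z(gp,gq)=|W|^o(p,q).\]
The result depends only on $z$, not on $g$. By the chain rule, $|f|^z_p\asymp|f|^w_p$ and $|W|^z\asymp|W|^w$ when $d(z,w)\leq1$. If $w=go$ and $J=J_g$, then \eqref{auto} gives
\begin{equation}\label{atom}
\psi^w_v=\zeta(v)\Big(\frac{J}{J(v)}\Big)^m\psi_v,\qquad\zeta(v)=e^{\mathrm it\arg J(v)}.
\end{equation}

Most estimates below are expressed with the functions
\[E_k(l)=\exp\big(l-2m\min\{l,k\}\big)\qquad(k,l\geq0).\]

\begin{lem}\label{transport}
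Let $\omega$ be a weight, let $h$ be measurable with $|h|\leq\omega$, and let
\[W(x,y)=\iint h(v,v')\,\psi^w_v(x)\overline{\psi^w_{v'}(y)}\,dv\,dv'.\]
Given $z,p,q$, put $k=(z|w)_p$ and $k'=(z|w)_q$. Let $p_l\in[p,w]$ and $q_{l'}\in[q,w]$ be the points at distance $l$ from $p$ and $l'$ from $q$. Then
\[|W|^z(p,q)\lesssim\sup_{l,l'}E_k(l)E_{k'}(l')\,\omega(p_l,q_{l'}).\]
The same conclusion holds for any kernel with $|W|^w\leq\omega$. The analogous statements hold in one variable.
\end{lem}

\begin{proof}
We may take $z=o$. For $v\in X$ put $l=(v|w)_p$ and $\sigma=(p|w)_v$, so that $d(p,v)=l+\sigma$. By \eqref{atom},
\[\delta(p)^{-t/2}|\psi^w_v(p)|=\frac{(\cosh d(p,w))^m}{(\cosh d(v,w))^m(\cosh d(p,v))^{m-t}}\asymp e^{tl-2\mu\sigma}.\]
Each derivative at $p$ costs a factor $\lesssim|\beta(p,w)|^{-1}+|\beta(p,v)|^{-1}$. By \eqref{basic} and (H2), the product of this factor with $\delta(p)$ is $\lesssim e^{-2\min\{k,l\}}$. Therefore
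\begin{equation}\label{trans}
|\psi^w_v|_p\lesssim e^{-2\mu\sigma}e^{-(1-t)l}E_k(l).
\end{equation}
By (H1), replacing $v$ by $p_l$ changes the weight by a factor $\lesssim e^{L\sigma}$. The integral in $v$ is then bounded by a sum over integers $l$ and $\sigma$, with a volume factor $e^{2n\sigma}$. The sum converges since $2\mu>L+2n$ and $t<1$. The second variable is treated in the same way. Finally, if $|W|^w\leq\omega$, then \eqref{repr} writes $W$ in the above form with $|h|\lesssim\omega$.
\end{proof}

Since $2m-1>L$, \emph{the values $l\leq k+O(1)$ contribute to the supremum no more than $l=0$, up to a constant}, and likewise for $l'$. This will be used repeatedly. For $z=w$ it gives $|W|^w\lesssim\omega$. In that case \eqref{trans} reads $|\psi_v|_p\lesssim e^{-2\mu d(p,v)}$.

For $|c|<L$, let $\cO_c$ be the Banach space of holomorphic functions with $\sup_pe^{-c\,d(o,p)}|f|_p<\infty$. Each $\pi(g)$ is bounded on it.

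\begin{lem}\label{pairing}
One has $\|f\|^2\asymp\int|f|_p^2\,dp$, and $\cO_{-M}\subset V\subset\cO_0$. Moreover
\begin{equation}\label{form}
B(f,f')=\int\delta(p)^\mu D'f(p)\,\overline{\lambda_p(f')}\,dp.
\end{equation}
If $c+c'<-2n$, this formula extends $B$ to $\cO_c\times\cO_{c'}$. The extension is Hermitian, is invariant under $\pi$, and satisfies $B(f,\beta(\cdot,x)^t)=f(x)$.
\end{lem}

\begin{proof}
By \eqref{berg}, $\int|f_k|^2\delta^{2\mu}\asymp(1+k)^{1-2\mu}\langle f_k,f_k\rangle_k$. Hence $\int|\lambda_p(f)|^2dp\asymp\|f\|^2$. The first assertions follow from \eqref{repr} and the bound $|\psi_v|_p\lesssim e^{-2\mu d(p,v)}$, by the Schur test and the Cauchy--Schwarz inequality. Next, $B(f,\psi_p)=\delta(p)^\mu D'f(p)$, so \eqref{repr} gives \eqref{form}.

The integral \eqref{form} is continuous on $\cO_c\times\cO_{c'}$ when $c+c'<-2n$. Truncating \eqref{repr} to large balls approximates any $f\in\cO_c$ by functions holomorphic near $\overline X$. By Lemma \ref{transport}, the approximation holds in $\cO_{c+\eta}$ for every small $\eta>0$. These functions belong to $V$, so the remaining properties follow by continuity.
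\end{proof}

\subsection{An algebra of kernels}

If $(z;p,q)$ has shape $(r,a,b)$, put
\[\omega^+_z(p,q)=\frac{e^{4a-Mb}}{(1+a+b)^2},\qquad\omega_z(p,q)=\max\{\omega_z^+(p,q),\ \omega_z^+(q,p)\}.\]
We define five Banach spaces of kernels. In each case the norm at $z$ is the supremum of $|W|^z$ divided by the indicated weight:
\[\cA:\ \omega^+_z,\qquad\cA^-:\ e^{-r}\omega^+_z,\qquad\cS:\ \omega_z,\qquad\cS^-:\ e^{-r}\omega_z,\qquad\cR:\ e^{5d(z,p)+5d(z,q)}.\]
The norms are written $\|\cdot\|_{\cA,z}$, and so on. The spaces do not depend on $z$, and the norms at $z$ and $w$ are uniformly equivalent when $d(z,w)\leq1$. With $\cA^*=\{S^*:S\in\cA\}$, we have $\cA+\cA^*\subset\cS\subset\cR$.

If $S\in\cA$, then $S^*(\cdot,x)\in\cO_{-M}$. For $f\in\cO_5$ we may therefore define $Sf(x)=B(f,S^*(\cdot,x))$. Similarly, the product
\[(W_1*W_2)(x,y)=B\big(W_2(\cdot,y),\,W_1^*(\cdot,x)\big)\]
is defined on $\cA\times\cR$ and on $\cR\times\cA^*$. It is natural, and $(W_1*W_2)^*=W_2^**W_1^*$. The kernel $\beta^t$ is a unit for it, and in this role we write $\one=\beta^t$. Differentiation gives $|\one|^z(p,q)\lesssim e^{-2\mu d(p,q)}$, so $\one\in\cA\cap\cA^*$.

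\begin{prop}\label{algebra}
The following hold, with bounds uniform in the base point.
\begin{enumerate}
\item The product is bounded from $\cA\times\cA$ to $\cA$ and from $\cA\times\cA^-$ to $\cA^-$. It makes $\cA$ an associative algebra.
\item The space $\cO_5$ is a left $\cA$-module and $\cR$ is an $(\cA,\cA^*)$-bimodule, with bounded actions.
\item Every $T\in\cA\cap\cA^*$ acts boundedly on $V$, with norm $\lesssim\|T\|_{\cA,o}+\|T^*\|_{\cA,o}$. Its adjoint for $B$ is $T^*$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{form} and naturality,
\[|W_1*W_2|^z(p,q)\lesssim\int|W_1|^z(p,v)\,|W_2|^z(v,q)\,dv,\]
and similarly for $Sf$. Write $d=d(p,q)$ and
\[\omega^+_z(p,q)=e^{-(2n+2)d}(1+d)^{-2}\,e^{(2n+6)(d(z,p)-d(z,q))}.\]
The last factor telescopes in $\omega_z^+(p,v)\omega^+_z(v,q)$. Put $l=(v|q)_p$ and $\sigma=(p|q)_v$, so that $d(p,v)=l+\sigma$ and $d(v,q)=d-l+\sigma$. By (H1),
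\[\int\frac{\omega_z^+(p,v)\,\omega^+_z(v,q)}{\omega^+_z(p,q)}\,e^\sigma dv\lesssim\sum_{0\leq l\leq d}\frac{(1+d)^2}{(1+l)^2(1+d-l)^2}\sum_{\sigma\geq0}e^{(2n+1-(4n+4))\sigma}\lesssim1.\]
Together with $(v|q)_z\geq(p|q)_z-\sigma$, this proves the bounds in 1.

If $(z;p,v)$ has shape $(r,a,b)$, then $\omega^+_z(p,v)e^{5d(z,v)}\leq e^{5d(z,p)}e^{-a-(M-5)b}$. By (H1), the integral of this in $v$ is $\lesssim e^{5d(z,p)}$. This proves the bounds in 2. All the iterated integrals converge absolutely, so the associativity statements follow from Fubini's theorem.

In 3, the geometric mean of the two bounds on $T$ gives $|T|^o(p,q)\lesssim e^{-(2n+2)d(p,q)}$ times the stated norm. The Schur test and Lemma \ref{pairing} show that $T$ is bounded on $V$. The formula for the adjoint is immediate on the functions $\beta(\cdot,x)^t$, which span a dense subspace.
\end{proof}

\section{A new family of representations}

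Subsection 2.1 splits a Hermitian element of $\cS$ as $S+S^*$ with $S\in\cA$. Subsections 2.2 and 2.3 solve the linearized equation, and Subsection 2.4 solves the non-linear one. The last two subsections apply the result to discrete groups.

\subsection{The triangular part of a kernel}

Let $\theta(\tau)=\max\{0,\min\{1,(1+\tau)/2\}\}$, and put
\[\theta_z(p,q)=\theta\Big(\log\frac{\cosh d(z,p)}{\cosh d(z,q)}\Big).\]
For $W\in\cS$, let $W^z(p,q)=(\lambda^z_p\otimes\overline{\lambda^z_q})(W)$ be its coefficients in the expansion \eqref{repr} based at $z$. Define
\[\Theta_zW(x,y)=\iint\theta_z(p,q)\,W^z(p,q)\,\psi^z_p(x)\overline{\psi^z_q(y)}\,dp\,dq.\]
This operation is natural. The important point is that changing $z$ changes it by a term with the extra decay $e^{-r}$.

\begin{prop}\label{theta}
Let $W\in\cS$.
\begin{enumerate}
\item If $W$ is Hermitian, then $\Theta_zW+(\Theta_zW)^*=W$.
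\item $\|\Theta_zW\|_{\cA,z}\lesssim\|W\|_{\cS,z}$ and $\|\Theta_zW\|_{\cA^-,z}\lesssim\|W\|_{\cS^-,z}$.
\item If $d(z,w)\leq1$, then $\|\Theta_wW-\Theta_zW\|_{\cA^-,z}\lesssim\|W\|_{\cS,z}$.
\end{enumerate}
\end{prop}

\begin{proof}
The first point holds because $\theta_z(p,q)+\theta_z(q,p)=1$. On the support of $\theta_z$ one has $a\geq b-O(1)$, hence $\omega_z\lesssim\omega_z^+$. So the second point follows from Lemma \ref{transport}.

For the third, take $z=o$ and $\|W\|_{\cS,o}=1$, and use the notation of \eqref{atom}. The function $\log J$ has uniformly bounded derivatives on $\overline X$. Put
\[\tilde\psi_v=\overline{\zeta(v)}\,\psi^w_v=(J/J(v))^m\psi_v,\qquad\tilde\lambda_p=\zeta(p)\lambda^w_p.\]
Using these instead of $\psi^w$ and $\lambda^w$ does not change $\Theta_w$. Let
\[\mathrm{err}(p,v)=|\beta(p,v)|^{1/2}e^{-2\mu d(p,v)}\lesssim e^{-d(o,p)}e^{-(2\mu-1)d(p,v)}.\]
We claim that
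\begin{equation}\label{close}
|\tilde\psi_v-\psi_v|_p\lesssim\mathrm{err}(p,v),\qquad|\tilde\lambda_p(\psi_v)-\lambda_p(\psi_v)|\lesssim\mathrm{err}(p,v).
\end{equation}
For the first bound, apply the Leibniz rule to $((J/J(v))^m-1)\psi_v$. If no derivative falls on the first factor, that factor is $\lesssim|p-v|\lesssim|\beta(p,v)|^{1/2}$. Otherwise $\psi_v$ is differentiated at most $m-1$ times, which gains a factor $|\beta(p,v)|$. For the second bound, the identity $\lambda_p(\psi_v)=c_{2\mu}(\delta(p)\delta(v))^\mu\beta(p,v)^{-2\mu}$ and \eqref{auto} give
\[\tilde\lambda_p(\tilde\psi_v)=e^{2\mathrm im(\arg J(p)-\arg J(v))}\lambda_p(\psi_v).\]
The phase is $1+O(|p-v|)$, and $|\tilde\lambda_p(\tilde\psi_v-\psi_v)|\lesssim|\tilde\psi_v-\psi_v|_p$. This proves \eqref{close}.

Expand $W$ by \eqref{repr}. Since $2\mu-1>L+2n$ and $r\leq\min\{d(o,p),d(o,q)\}$, the second bound in \eqref{close} shows that $\widetilde W(p,q)=(\tilde\lambda_p\otimes\overline{\tilde\lambda_q})(W)$ satisfies $|\widetilde W-W^o|\lesssim e^{-r}\omega_o$. Also $\cosh d(w,p)=|J(p)|\cosh d(o,p)$, so $|\theta_w-\theta_o|(p,q)\lesssim|p-q|\lesssim e^{-r}$. Thus
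\[|\theta_w\widetilde W-\theta_oW^o|\lesssim e^{-r}\omega^+_o.\]
By Lemma \ref{transport}, replacing $\theta_w\widetilde W$ by $\theta_oW^o$ in the integral for $\Theta_wW$ makes an error bounded in $\cA^-$. By the first bound in \eqref{close}, so does replacing $\tilde\psi$ by $\psi$ in each variable. The result of these replacements is $\Theta_oW$.
\end{proof}

\subsection{A reproducing formula without base point}

In this subsection $G$ acts on kernels by $f\mapsto f(g^{-1}\cdot,g^{-1}\cdot)$ when they are denoted by a lower case letter, as it does on $W/\beta^t$. Consider
\[\Delta=\beta(x,y)\Big(\sum_i\partial_{x_i}\partial_{\bar y_i}-R_xR_{\bar y}\Big),\qquad\Phi_{v,v'}(x,y)=\frac{\beta(x,y)\,\beta(v',v)}{\beta(x,v)\,\beta(v',y)}.\]
On the diagonal, $\Delta$ is a positive multiple of the Laplace--Beltrami operator. Hence it commutes with $G$. The cross-ratio $\Phi$ is invariant under the diagonal action of $G$ on its four arguments. A direct computation gives, for real $j$,
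\begin{equation}\label{lap}
\Delta\beta^j=j(j-n)\beta^j-j^2\beta^{j+1}.
\end{equation}
As $\Phi_{o,o}=\beta$, the same identity holds for $\Phi_{v,v}$ by invariance. For integers $j$ it then holds for all $\Phi_{v,v'}$, because both sides are antiholomorphic in $v$ and holomorphic in $v'$. With $N=s+m$, define
\[\cL=\prod_{j=s}^{N-1}\frac{j(j-n)-\Delta}{j^2},\qquad\cI h=c_N^2\iint h(v,v')\,\Phi_{v,v'}^s\,(\cosh d(v,v'))^{-2N}\,dv\,dv'.\]
Then $\cL\Phi_{v,v'}^s=\Phi_{v,v'}^N$. The operator $\cL$ has polynomial coefficients and order at most $m$ in each variable.

We will use the \emph{defect}
\[\chi=d(x,v)+d(v,v')+d(v',y)-d(x,y)\geq0,\]
which satisfies
\begin{equation}\label{defect}
|\Phi_{v,v'}(x,y)|\,(\cosh d(v,v'))^{-2}\asymp e^{-\chi}.
\end{equation}

\begin{lem}\label{inverse}
If $U\in\cS$ and $f=U/\beta^t$, then $\cI\cL f=f$.
\end{lem}

\begin{proof}
Since $|\beta(x,y)|^2\geq\delta(x)\delta(y)$, both $f$ and $\cL f$ are bounded by a multiple of $e^{c(d(o,x)+d(o,y))}$, where $c=4m+4$. Note that $s>c+2n+1$. Applying \eqref{berg} to $\beta^{-N}\cL f$ in both variables gives
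\[\cL f=c_N^2\iint\cL f(v,v')\,\Phi^N_{v,v'}(\cosh d(v,v'))^{-2N}dv\,dv'=\cL\cI\cL f.\]
So $f_1=\cI\cL f-f$ satisfies $\cL f_1=0$.

If $d(x,y)\leq2$, then $\chi\geq d(x,v)+d(x,v')-4$. By \eqref{defect}, $|f_1(x,y)|$ is then bounded by a multiple of $\delta(x)^{-c}$. By the Cauchy estimates and the invariance of $\Delta$, every $\Delta^if_1$ has the same growth on the diagonal.

We may therefore remove the factors of $\cL$ one at a time. It suffices to show that a real function $h$ on $X$ vanishes if $\Delta h=j(j-n)h$ for some $j\geq s$ and $h\delta^c$ is bounded. By \eqref{lap},
\[\Delta\delta^{-c-1}\leq(c+1)(c+1+n)\delta^{-c-1}\leq j(j-n)\delta^{-c-1}.\]
For $\eta>0$, the functions $\pm h-\eta\delta^{-c-1}$ tend to $-\infty$ at the boundary. By the maximum principle they are non-positive. Hence $h=0$.
\end{proof}

Next we estimate superpositions of the kernels
\[\Psi_{v,v'}=\beta^t\,\Phi_{v,v'}^s\,(\cosh d(v,v'))^{-2s-t}.\]
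For real $\varphi\in L^\infty(X)$, define the Hermitian kernel
\begin{equation}\label{uphi}
u_\varphi=\int\varphi(v)\Psi_{v,v}\,dv=\beta^t\int\varphi(v)\,\Phi^s_{v,v}\,dv.
\end{equation}

\begin{lem}\label{super}
Let $\omega$ be a weight, let $|h|\leq\omega$, and let $W=\iint h(v,v')\Psi_{v,v'}\,dv\,dv'$. Let $(z;p,q)$ have shape $(r,a,b)$, and let $p_l,q_{l'}\in[p,q]$ be the points at distance $l$ from $p$ and $l'$ from $q$. Then
\[|W|^z(p,q)\lesssim\sup_{l+l'\leq a+b}E_a(l)E_b(l')\,\omega(p_l,q_{l'}).\]
Moreover $\|u_\varphi\|_{\cS,z}\lesssim\|\varphi\|_\infty$ for every $z$, and the map $\varphi\mapsto u_\varphi$ is injective.
\end{lem}

\begin{proof}
Take $z=o$, and let $\chi$ be the defect for $(x,y)=(p,q)$. Each derivative in the first variable costs a factor $\lesssim|\beta(p,q)|^{-1}+|\beta(p,v)|^{-1}$, and similarly in the second. By \eqref{basic} and \eqref{defect}, $|\Psi_{v,v'}|^o(p,q)\lesssim e^{-s\chi}P(v,v')$, where
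\[\log P(v,v')=t\big(d(p,q)-d(v,v')\big)-2m\min\{a,(o|v)_p\}-2m\min\{b,(o|v')_q\}.\]
Put $l=(v|q)_p$ and $l'=\min\{(v'|p)_q,\ a+b-l\}$. The triangle inequality gives
\[(p|q)_v\leq\chi/2,\qquad(p|q)_{v'}\leq\chi/2,\qquad l+(v'|p)_q\leq a+b+\chi.\]
By (H1), $d(v,p_l)\leq\chi/2+O(1)$ and $d(v',q_{l'})\leq3\chi/2+O(1)$. The function $\log(P\omega)$ is $(L+2m+1)$-Lipschitz in each variable. By (H2),
\[P(p_l,q_{l'})\lesssim e^{-(1-t)(l+l')}E_a(l)E_b(l').\]
The pairs $(v,v')$ with given integer parts of $l$, $l'$ and $\chi$ form a set of volume $\lesssim e^{4n\chi}$. Since $s>2(L+2m+1)+4n$, summation proves the first claim.

The same computation with $v'=v$ bounds $|u_\varphi|^o(p,q)$ by a constant times
\[\|\varphi\|_\infty\sup_{l+l'=a+b}E_a(l)E_b(l').\]
If $l'\geq b$, then $E_a(l)E_b(l')\leq e^{a+b-2mb}\lesssim\omega^+_o(p,q)$. The case $l\geq a$ is symmetric.

Finally, suppose $u_\varphi=0$. Expanding $u_\varphi/\beta^{s+t}$ in power series shows that all the moments of the finite measure $\varphi(v)\delta(v)^sdv$ vanish. Hence $\varphi=0$.
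\end{proof}

\subsection{The linear equation}

A \emph{field} is a family of kernels $Y=(Y_z)_{z\in X}$ that depends continuously on $z$ for locally uniform convergence. Put
\[[Y]=\sup_{d(z,w)\leq1}\|Y_z-Y_w\|_{\cS^-,z}.\]
Only the differences are constrained here: the kernels $Y_z$ need not belong to $\cS$. The next proposition says that they do after one adds a single kernel to all of them.

\begin{prop}\label{key}
There is a natural linear map $\cH$, defined on the fields with $[Y]<\infty$ and commuting with $W\mapsto W^*$, such that
\begin{enumerate}
\item $(\cH Y)_z-Y_z$ does not depend on $z$;
\item $\|(\cH Y)_z\|_{\cS,z}\lesssim[Y]$ for every $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z_*=z_*(p,q)$ be the midpoint of $[p,q]$. Define
\[h_z(p,q)=\cL\Big(\frac{Y_z-Y_{z_*}}{\beta^t}\Big)(p,q),\qquad(\cH Y)_z=W_z=\beta^t\,\cI h_z.\]
In the first formula $z_*$ is held fixed while $\cL$ is applied. The function $h_z$ is continuous, and Step 1 will show that $\cI h_z$ converges. Linearity, naturality and compatibility with $*$ are clear. Since $h_z-h_w=\cL((Y_z-Y_w)/\beta^t)$, Lemma \ref{inverse} gives
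\begin{equation}\label{same}
W_z-W_w=Y_z-Y_w.
\end{equation}
This is the first claim. To prove the second, assume $[Y]\leq1$.

Let $(z;p,q)$ have shape $(r,a,b)$. Subdivide $[z,z_*]$ by points $z_0=z,z_1,\dots$, ending at $z_*$, with all steps of length $1$ except possibly the last. Put $U_i=Y_{z_i}-Y_{z_{i+1}}$, so that $\|U_i\|_{\cS^-,z_i}\leq1$. If $a\geq b$, the shape of $(z_i;p,q)$ is, up to $O(1)$,
\begin{equation}\label{chain}
\begin{cases}(r-i,\ a,\ b)&\text{if }i\leq r,\\(0,\ a-j,\ b+j)&\text{if }i=r+j,\ \ 0\leq j\leq(a-b)/2.\end{cases}
\end{equation}
Thus $\omega_{z_i}(p,q)\asymp\omega_z(p,q)$ in the first case, and $\omega_{z_i}(p,q)\asymp e^{-(M+4)j}\omega_z(p,q)$ in the second. The case $a\leq b$ is symmetric.

\medskip\noindent\emph{Step 1. One has $|h_z(p,q)|\lesssim e^{2\mu d(p,q)}\,e^{5r}\omega_z(p,q)$.}

We first prove this bound for $|\cL(U/\beta^t)(p,q)|$, where $U$ is any kernel with $\|U\|_{\cS,z}\leq1$. By naturality, we may assume that $o$ is the point of $[p,q]$ at distance $a$ from $p$. Then $1\leq\beta(p,q)\leq2$, so
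\[|\cL(U/\beta^t)(p,q)|\lesssim(\delta(p)\delta(q))^{-\mu}|U|^o(p,q)\asymp e^{2\mu d(p,q)}|U|^o(p,q).\]
By Lemma \ref{transport},
\[|U|^o(p,q)\lesssim\sup_{l,l'}E_a(l)E_b(l')\,\omega_z(p_l,q_{l'}),\qquad p_l\in[p,z],\quad q_{l'}\in[q,z].\]
The terms with $l\leq a$ and $l'\leq b$ are $\lesssim\omega_z(p,q)$. For the others, write $l=l_0+j$ with $l_0=\min\{l,a\}$, and $j'=\max\{l'-b,0\}$. By symmetry suppose $0\leq j\leq j'\leq r$ and $j'>0$. The shape of $(z;p_l,q_{l'})$ is $(r-j',\ a-l_0+j'-j,\ 0)$ up to $O(1)$. The term is therefore
\[\lesssim e^{-(2m-1)(l_0+b)+j+j'}\,\frac{e^{4(a-l_0+j'-j)}}{(1+a-l_0)^2}\lesssim e^{5r}\,\frac{e^{4a-(2m-1)b}}{(1+a)^2}\lesssim e^{5r}\omega^+_z(p,q).\]
This proves the bound for $U$. Apply it to each $U_i$, with base point $z_i$. By \eqref{chain} the resulting bounds decrease geometrically in $i$. Since $Y_z-Y_{z_*}=\sum U_i$, Step 1 follows.

\medskip\noindent\emph{Step 2. One has $|W_z|^z(p,q)\lesssim e^{5r+3|a-b|}\omega_z(p,q)$.}

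By Step 1, $W_z=\iint h\,\Psi_{v,v'}$ with $|h|$ bounded by a constant times the weight $e^{5r}\omega_z$. Apply Lemma \ref{super}. The terms with $l\leq a$ and $l'\leq b$ are $\lesssim e^{5r}\omega_z(p,q)$. For the others, by symmetry, let $l'=b+j$ with $0<j\leq a-l$. The shape of $(z;p_l,q_{l'})$ is $(r+j,\ a-l-j,\ 0)$ up to $O(1)$. The term is
\[\lesssim e^{-(2m-1)(l+b)+j}\,e^{5(r+j)}\,e^{4(a-l-j)}\leq e^{5r+6a-(2m-1)b}\lesssim e^{5r+3(a-b)}\omega^+_z(p,q).\]
This proves Step 2.

\medskip\noindent\emph{Step 3. One has $|W_z|^z(p,q)\lesssim\omega_z(p,q)$.}

The extra factor in Step 2 is trivial when the base point is the midpoint, so we move the base point there. Suppose $a\geq b$. By \eqref{same},
\[W_z=W_{z_*}+\sum_iU_i.\]
We estimate each summand by Lemma \ref{transport}, with $w=z_i$ for $U_i$ and $w=z_*$ for $W_{z_*}$. In the latter case the weight is the one of Step 2, based at $z_*$. All these points $w$ are within $O(1)$ of $[z,p]$. Hence $k=d(p,w)+O(1)$, and it suffices to consider $l=0$.

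If $i\leq r$, then $z_i$ is also within $O(1)$ of $[z,q]$. So $|U_i|^z(p,q)\lesssim e^{-(r-i)}\omega_z(p,q)$, and these terms have the required sum.

Now let $w$ be at distance $r+j$ from $z$, with $0\leq j\leq(a-b)/2$ up to $O(1)$. Then $k'=b+O(1)$. The weight based at $w$ is bounded by $e^{5r'+c|a'-b'|}\omega_w$ on triples of shape $(r',a',b')$, with $c=0$ for $U_i$ and $c=3$ for $W_{z_*}$.

The values $l'\leq b$ contribute $\lesssim\omega_w(p,q)\asymp e^{-(M+4)j}\omega_z(p,q)$. For $W_{z_*}$ this uses that $(z_*;p,q)$ has two equal legs. For $l'=b+j'$ with $0<j'\leq j$, the shape of $(w;p,q_{l'})$ is $(0,\ a-j,\ j-j')$ up to $O(1)$. Since $a-j\geq(a+b)/2$ and $a-j\geq j$, again up to $O(1)$, such values contribute
\[\lesssim e^{-(2m-1)b+j}\,\frac{e^{(4+c)(a-j)}}{(1+a+b)^2}.\]
For $c=0$ this is $\lesssim e^{-3j}\omega_z(p,q)$, which is summable in $j$. For $W_{z_*}$ we have $c=3$ and $a-j=b+j+O(1)$, so it is
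\[\lesssim e^{4a-(2m-4)b}(1+a+b)^{-2}\leq\omega_z(p,q).\]
Adding up the contributions proves Step 3 and the proposition.
\end{proof}

\subsection{The non-linear equation}

Let $\cU$ be the real Banach space of Hermitian kernels $u$ with
\[\|u\|=\sup_z\|u\|_{\cS,z}<\infty.\]
By Lemma \ref{super}, $\varphi\mapsto u_\varphi$ is a bounded injective map into $\cU$. It is natural.

\begin{teo}\label{gram}
There are a constant $C$ and natural fields $A_k=(A_{k,z})_z$, $k\geq1$, where $A_k$ is a homogeneous polynomial of degree $k$ in $u\in\cU$, such that
\[\|A_{k,z}\|_{\cA,z}\leq(C\|u\|)^k,\qquad A_{1,z}+A_{1,z}^*=u.\]
If $C\|u\|<1$ and $A_z=\one+\sum_kA_{k,z}$, then the kernel $K=A_z*A_z^*$ does not depend on $z$.
\end{teo}

\begin{proof}
Put $A_{1,z}=\Theta_zu$. We construct the $A_k$ by induction so that the quantities
\[x_k=\sup_z\|A_{k,z}\|_{\cA,z}+\sup_{d(z,w)\leq1}\|A_{k,w}-A_{k,z}\|_{\cA^-,z}\]
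are finite, and so that the terms of degree at most $k$ in $A_z*A_z^*$ do not depend on $z$. For $k=1$ this follows from Proposition \ref{theta}, with $x_1\lesssim\|u\|$.

Let $k\geq2$ and suppose $A_1,\dots,A_{k-1}$ are given. Consider the Hermitian field
\[Y_z=\sum_{0<i<k}A_{i,z}*A_{k-i,z}^*.\]
We claim that $[Y]<\infty$. Introduce a formal real variable $\tau$, and put $S_z=\one+\sum_{i<k}\tau^iA_{i,z}$. This series is invertible in $\cA[[\tau]]$. Fix $z,w$ with $d(z,w)\leq1$, and put $Z=S_w-S_z\in\tau\cA^-[[\tau]]$. By Proposition \ref{algebra},
\[S_w*S_w^*-S_z*S_z^*=S_z*Q*S_w^*,\]
where
\[Q=S_z^{-1}*S_w-(S_w^{-1}*S_z)^*=S_z^{-1}*Z+(S_w^{-1}*Z)^*.\]
By induction the left hand side is $\tau^k(Y_w-Y_z)$ plus terms of higher order. Both $S_z$ and $S_w^*$ have constant term $\one$. So $Q$ also vanishes to order $k-1$, and its coefficient of $\tau^k$ is $Y_w-Y_z$. As $Z$ has no term of degree $k$, this is also the coefficient of $\tau^k$ in
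\[(S_z^{-1}-\one)*Z+\big((S_w^{-1}-\one)*Z\big)^*.\]
Since $\cA*\cA^-\subset\cA^-$, we obtain, for a constant $C_1$ depending only on $n$ and $t$,
\begin{equation}\label{major}
[Y]\leq\sum_{j\geq2}C_1^j\sum_{k_1+\dots+k_j=k}x_{k_1}\cdots x_{k_j}.
\end{equation}

Now define
\[A_{k,z}=-\Theta_z(\cH Y)_z.\]
The term of degree $k$ in $A_z*A_z^*$ is $A_{k,z}+A_{k,z}^*+Y_z=Y_z-(\cH Y)_z$. By Proposition \ref{key}, it does not depend on $z$. Furthermore,
\[A_{k,z}-A_{k,w}=\Theta_w(Y_w-Y_z)+(\Theta_w-\Theta_z)(\cH Y)_z.\]
Propositions \ref{theta} and \ref{key} therefore give $x_k\lesssim[Y]$. Continuity in $z$ follows by dominated convergence. Naturality and polynomial dependence on $u$ are preserved at each step. This completes the induction.

By homogeneity we may assume $\|u\|=1$. After increasing $C_1$, inequality \eqref{major} shows that $x_k$ is at most the $k$-th Taylor coefficient of the solution $y(\tau)$ of
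\[y=C_1\tau+\frac{C_1^2y^2}{1-C_1y},\qquad y(0)=0.\]
This solution is holomorphic near $0$ by the implicit function theorem. Hence $x_k\leq C^k$ for some $C$. The series for $A_z$ converges in $\cA$, and the series for $A_z*A_z^*$ converges in $\cR$.
\end{proof}

By polarization, $u\mapsto A_z$ is real-analytic on a ball of $\cU$, with bounds uniform in $z$. On a small ball, $A_z$ is invertible in $\cA$. Moreover $\|K-\one-u\|_{\cR,z}\lesssim\|u\|^2$ for every $z$.

\begin{proof}[Proof of Theorem \ref{C}]
Apply Theorem \ref{gram} to $u=u_\varphi$, and put $F(x)=A_o^*(\cdot,x)$. This function of the first variable lies in $\cO_{-M}\subset V$, and it depends antiholomorphically on $x$. By the definition of the product,
\[K(x,y)=B(F(y),F(x)).\]
The vectors $F(x)$ are total in $V$. Indeed, if $f\in V$ is orthogonal to all of them, then $A_of=0$, so $f=A_o^{-1}A_of=0$ in $\cO_5$.

\smallskip\noindent\emph{The embedding.} Let $\kappa=K/\beta^t$. Taking $x$ as base point shows that, for every $R_0$,
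\[|\kappa(x,y)-1|\leq C(R_0)\|\varphi\|_\infty\qquad\text{if }d(x,y)\leq R_0.\]
For small $\varepsilon$ we get $K(x,x)>0$. So $f_\varphi(x)=[F(x)]$ defines a holomorphic map to $\hi_\C$. It satisfies
\[\log\cosh d(f_\varphi x,f_\varphi y)=t\log\cosh d(x,y)+\tfrac12\log\frac{\kappa(x,y)\kappa(y,x)}{\kappa(x,x)\kappa(y,y)}.\]
The last term is a mixed second difference of $\log\kappa$. By the Cauchy estimates, it is bounded by $C'(R_0)\|\varphi\|_\infty d(x,y)^2$ when $d(x,y)\leq R_0$. Hence, if $\varepsilon$ is small in terms of $R_0$,
\[\tfrac t2\,d(x,y)\leq d(f_\varphi x,f_\varphi y)\leq d(x,y)\qquad\text{for }d(x,y)\leq R_0.\]
In a geodesic Gromov hyperbolic space, a path which is a quasi-geodesic with given constants on a sufficiently large scale is a global quasi-geodesic, with uniform constants \cite[Chapter 3, Theorem 1.4]{CDP}. Taking $R_0$ large, we conclude that $f_\varphi$ is a bi-Lipschitz embedding.

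\smallskip\noindent\emph{The representation.} Put $T_{z,w}=A_z^{-1}*A_w\in\cA$. Since $A_z*A_z^*=A_w*A_w^*$, we have $T_{z,w}^*=T_{w,z}$, which is the inverse of $T_{z,w}$. Thus $T_{z,w}\in\cA\cap\cA^*$. By Proposition \ref{algebra}, it is an invertible bounded operator on $V$ that preserves $B$ and depends analytically on $\varphi$. Also $A_z^*=T_{z,w}*A_w^*$.

If $g\in G$ fixes $\varphi$, naturality gives $A_{go}=gA_o$ and $gK=K$. Define
\[\tilde\rho_\varphi(g)=T_{o,go}\,\pi(g).\]
The preceding identities give
\begin{equation}\label{equiv}
\tilde\rho_\varphi(g)F(x)=\overline{J_g(gx)^{-t}}\,F(gx).
\end{equation}
The scalars in \eqref{equiv} do not depend on $\varphi$, and the $F(x)$ are total. So $\tilde\rho_\varphi$ is a projective representation with the same multiplier as $\pi$. Let $\rho_{t,\varphi}$ be its projectivization. Then $f_\varphi$ is equivariant, the family is analytic, and $\rho_{t,0}=\rho_t$.
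\end{proof}

\subsection{Representations of lattices}

View $\hi_\C$ as the unit ball of a Hilbert space. A quasi-isometric embedding of geodesic Gromov hyperbolic spaces extends continuously to the boundaries \cite{Va}. The topology of $\hi_\C\cup\partial\hi_\C$ is the norm topology of the closed ball \cite[Proposition 3.5.3]{DSU}. Hence $f_\varphi$ extends to a norm-continuous map on $\overline X$, and the maximum principle applies to its coordinates.

\begin{proof}[Proof of Theorem \ref{A}]
Restrict the representations of Theorem \ref{C} to $\Gamma$. They are faithful and non-elementary because $f_\varphi$ is an equivariant bi-Lipschitz embedding. The limit set of $\Gamma$ is $\partial X$. So the closure of any invariant complex hyperbolic subspace contains $f_\varphi(\partial X)$. Such a subspace is the trace on the ball of a closed complex affine subspace. By the maximum principle it contains $f_\varphi(X)$, which is total. This proves irreducibility.

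Suppose that an isometry $\sigma$ conjugates $\rho_{t,\varphi}$ to $\rho_{t,\varphi'}$. We mark with a prime the objects attached to $\varphi'$. The maps $\sigma f_\varphi$ and $f_{\varphi'}$ are at bounded distance on $\Gamma o$, so they agree on $\partial X$. The isometry $\sigma$ is holomorphic or antiholomorphic \cite[Theorem 2.2.3]{DSU}. In both cases the coordinates of the two maps are harmonic for the Euclidean metric, so $\sigma f_\varphi=f_{\varphi'}$. As $f_{\varphi'}$ is not constant, $\sigma$ is holomorphic. Therefore
\[K'(x,y)=h(x)\overline{h(y)}\,K(x,y)\]
for some holomorphic function $h$ without zeros. The function $\log|h|$ is pluriharmonic, bounded and $\Gamma$-invariant. Since $\Gamma$ acts ergodically on $\partial X$, it is constant. Thus $K'=cK$, with $|c-1|\lesssim\varepsilon$.

Write $u=u_\varphi$, $u'=u_{\varphi'}$ and $Z=A'_z-A_z$. Analyticity and Theorem \ref{gram} give
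\[\|Z\|_{\cA,z}\lesssim\|u'-u\|,\qquad\|Z+Z^*-(u'-u)\|_{\cS,z}\lesssim\varepsilon\|u'-u\|.\]
On the other hand, $K'=cK$ means that $A_z^{-1}*A'_z=c\,(A_z'^{-1}*A_z)^*$, that is,
\[\one+A_z^{-1}*Z=c\,\big(\one-(A_z'^{-1}*Z)^*\big).\]
Hence $\|Z+Z^*-(c-1)\one\|_{\cS,z}\lesssim\varepsilon\|Z\|_{\cA,z}$. Taking the supremum over $z$,
\begin{equation}\label{inj}
\|u'-u-(c-1)\one\|\lesssim\varepsilon\|u'-u\|.
\end{equation}
For any $W\in\cU$ one has $|W(x,x)|\leq\|W\|\,\delta(x)^t$. By \eqref{uphi},
\[\frac{(u'-u)(x,x)}{\delta(x)^t}=\int(\varphi'-\varphi)(v)\,(\cosh d(x,v))^{-2s}dv,\]
and this function has mean zero on $\Gamma\backslash X$. Averaging \eqref{inj} along the diagonal therefore gives $|c-1|\lesssim\varepsilon\|u'-u\|$. Using \eqref{inj} again, $\|u'-u\|\lesssim\varepsilon\|u'-u\|$. If $\varepsilon$ is small, in terms of $n$ and $t$ only, then $u'=u$. By Lemma \ref{super}, $\varphi'=\varphi$.
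\end{proof}

\subsection{Variation of the lengths}

Let $\xi$ be a geodesic line of $X$ with endpoints $\xi_-$ and $\xi_+$. For integers $j\geq s$, put
\[P_{\xi,j}(v)=\re\,\Phi_{v,v}(\xi_-,\xi_+)^j.\]
This does not depend on the orientation of $\xi$. If $v=go$, then $\Phi_{v,v}(\xi_-,\xi_+)=1-\langle g^{-1}\xi_-,g^{-1}\xi_+\rangle$. This number equals $2$ if $v\in\xi$, and has modulus less than $2$ otherwise. Also $|\Phi_{v,v}(x,y)|\asymp e^{-2d(v,[x,y])}$ by \eqref{basic} and (H1), and this extends to boundary points.

\begin{lem}\label{length}
Let $\gamma\in G$ be hyperbolic with axis $\xi$. For small $\gamma$-invariant $\varphi$, the length $\ell(\rho_{t,\varphi}(\gamma))$ depends analytically on $\varphi$. Its value at $0$ is $t\ell(\gamma)$, and its differential at $0$ is
\[\varphi\longmapsto\int_{\langle\gamma\rangle\backslash X}\varphi\,P_{\xi,s}.\]
\end{lem}

\begin{proof}
The isometry $\rho_{t,\varphi}(\gamma)$ is hyperbolic because $f_\varphi$ is bi-Lipschitz. The operator $\tilde\rho_\varphi(\gamma)$ thus has a simple eigenvalue $\Lambda(\varphi)$ of modulus $\exp\ell(\rho_{t,\varphi}(\gamma))>1$, and the rest of its spectrum lies in the closed unit disc. So $\Lambda$ is analytic. The value at $0$ follows from the formula for $f_0$.

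Fix $z\in\xi$, replace $\varphi$ by $\tau\varphi$, and consider $B(\tilde\rho_{\tau\varphi}(\gamma)^kF(z),F(z))$. This extends holomorphically to a disc around $\tau=0$ which does not depend on $k$. On a smaller such disc, the spectral decomposition writes it as
\[\Lambda(\tau\varphi)^k\big(c(\tau)+o(1)\big),\]
uniformly as $k\to\infty$. Here $c(0)\neq0$, since a positive vector is not orthogonal to a non-zero isotropic one. By \eqref{equiv}, the same quantity is $K(z,\gamma^kz)$ times a scalar independent of $\tau$. Take logarithmic derivatives at $\tau=0$, using the Cauchy estimates. The derivative of the length is then
\[\lim_{k\to\infty}\frac1k\re\frac{u_\varphi}{\beta^t}(z,\gamma^kz)=\lim_{k\to\infty}\frac1k\sum_{i\in\mathbf Z}\int_\Omega\varphi(v)\re\,\Phi_{v,v}(\gamma^{-i}z,\gamma^{k-i}z)^s\,dv,\]
where $\Omega$ is the set of points whose projection to $\xi$ lies in $[z,\gamma z)$. The summands are uniformly bounded. They decay exponentially with the distance from $i$ to $[0,k]$. By dominated convergence they tend to $\int_\Omega\varphi P_{\xi,s}$ when $i$ and $k-i$ tend to $+\infty$. The formula follows.
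\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $\F=\C$, let $\Gamma'=\Gamma$. If $\F=\R$, identify $\Hy^n_\R$ with $X\cap\R^n$ and $PO(1,n)$ with its stabilizer in $G$, and let $\Gamma'$ be generated by $\Gamma$ and complex conjugation. We use $\Gamma'$-invariant functions $\varphi$.

In the real case, naturality gives $\iota A_z=A_z$ for real $z$. Hence $\tilde\rho_\varphi(\Gamma)$ preserves the real form $V_\R=\{f\in V:\iota f=f\}$, and $F(x)\in V_\R$ for real $x$. So $\rho_{t,\varphi}(\Gamma)$ preserves a copy of $\hi_\R$, and $f_\varphi$ maps $\Hy^n_\R$ into it. Translation lengths are unchanged by restricting to this convex subspace.

In both cases, by the inverse function theorem, it remains to show that the $k$ linear forms given by Lemma \ref{length} are independent on $\Gamma'$-invariant functions. Let $\xi_i$ be the axis of $\gamma_i$, and put
\[Q_{i,j}=\sum_{\xi\in\Gamma\xi_i}P_{\xi,j}\qquad(j\geq s).\]
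Since $\Gamma$ is discrete, the number of lines of $\Gamma\xi_i$ within distance $\sigma$ of a given point grows at most like $e^{2n\sigma}$. So these series converge locally uniformly. Their sums are continuous and $\Gamma'$-invariant. After unfolding, the $i$-th linear form is a positive multiple of $\varphi\mapsto\int_{\Gamma'\backslash X}\varphi\,Q_{i,s}$.

A linear relation between the forms thus gives $\sum_ic_iQ_{i,s}=0$ on $X$. The function $\Phi_{v,v}(x,x)=(\cosh d(x,v))^{-2}$ is symmetric in $x$ and $v$. Hence \eqref{lap} also holds for $\Phi_{v,v}(x,y)$ with $\Delta$ acting on $v$: first for $x=y$, then for all $x,y$ because both sides are kernels, and then for distinct boundary points by continuity. Therefore, in the sense of distributions,
\[\Delta Q_{i,j}=j(j-n)Q_{i,j}-j^2Q_{i,j+1}.\]
By induction, $\sum_ic_iQ_{i,j}=0$ for every $j\geq s$.

Fix an index $i_0$. Choose a point $v\in\xi_{i_0}$ that lies on no other line of the countable family $\bigcup_i\Gamma\xi_i$. By dominated convergence, as $j\to\infty$, the number $2^{-j}Q_{i,j}(v)$ tends to $1$ if $i=i_0$ and to $0$ otherwise. Hence $c_{i_0}=0$, and the linear forms are independent.
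\end{proof}

\end{document}
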